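\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\noindent \textbf{Remark}.}{\hfill $\square$}
\newenvironment{proofof}[1]{\noindent \textit{Proof of #1.}}{\hfill $\square$}
\numberwithin{equation}{section}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cE}{\mathscr{E}}

\title[The Wiener Test for the 3D Lam\'{e} System]{Validity and Failure of the Wiener Test for the 3D Lam\'{e} System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Abstract}
We find the exact range of the elastic parameter $\alpha$ in which the 3D Lam\'{e} system is positive definite with its fundamental matrix as weight. Its endpoints are approximately $-0.859$ and $27.633$. In the interior of this range, a boundary point is regular if and only if the classical Wiener integral diverges. The divergence is necessary for every $\alpha>-1$, but it is not always sufficient. For $\alpha$ close to $-1$, for all large $\alpha$, and for the Stokes system, we construct a solution with smooth data that is unbounded near a point satisfying the Wiener condition.

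\section{The Main Results}
Luo and Maz'ya \cite{LM} studied boundary regularity in arbitrary open sets for the 3D Lam\'{e} system
\[
  Lu=-\Delta u-\alpha\grad\divg u,\qquad \alpha>-1,
\]
where $\alpha=1/(1-2\nu)$ and $\nu$ is the Poisson ratio. Their method, which comes from \cite{M02}, rests on a weighted integral inequality. They proved the inequality for $\alpha$ between approximately $-0.194$ and $1.524$, and deduced that Wiener's condition is then sufficient for regularity. They also showed that the inequality fails below approximately $-0.902$ and above approximately $39.450$. The same ranges appear in their later paper \cite{LM15}, and we know of no improvement; see \cite{M15} for a survey.

Three questions remain. What is the true range of the inequality? Is Wiener's condition necessary? Is it sufficient for every $\alpha$? Even the boundedness of solutions of the Lam\'{e} and Stokes systems in arbitrary domains is stated as an open problem in \cite{LM15}, although it is known in piecewise smooth and Lipschitz domains in $\dR^3$ \cite{MP,DK,Shen}. We answer the three questions, and we solve the boundedness problem in the negative.

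Write $r=|x|$ and $\omega=x/|x|$, let $D$ be the gradient, and let $B_\rho$ be the open ball of radius $\rho$ about the origin $O$. The fundamental matrix of $L$ is
\[
  \Phi(x)=c_\alpha r^{-1}\Bigl(I+\frac{\alpha}{\alpha+2}\,\omega\omega^T\Bigr),\qquad c_\alpha=\frac{\alpha+2}{8\pi(\alpha+1)}.
\]
Integrals and norms with no indicated domain are taken over $\dR^3$, and $\|\cdot\|$ is the $L^2$ norm. We use the same symbols for spaces of scalar and of vector functions.

\begin{definition}
We call $L$ positive definite with weight $\Phi$ if $\int Lu\cdot\Phi u\,dx\ge0$ for every real vector field $u\in C_0^\infty(\dR^3\setminus\{O\})$.
\end{definition}

\begin{theorem}\label{thm_wpd}
The system $L$ is positive definite with weight $\Phi$ if and only if
\begin{equation}\label{eq_range}
  \alpha^4\le 24(\alpha+1)^2(\alpha+2),
\end{equation}
that is, $\alpha_-\le\alpha\le\alpha_+$, where $\alpha_-\approx-0.859$ and $\alpha_+\approx27.633$. If $\alpha_-<\alpha<\alpha_+$, there is $c=c(\alpha)>0$ such that
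\begin{equation}\label{eq_coercive}
  \int Lu\cdot\Phi u\,dx\ge\frac12|u(O)|^2+c\int|Du|^2\,\frac{dx}{|x|},\qquad u\in C_0^\infty(\dR^3).
\end{equation}
\end{theorem}

The upper limit on the Poisson ratio thus rises from about $0.172$ to about $0.482$. We prove this theorem in Section \ref{sec_wpd}.

For an open set $\Omega\subset\dR^3$, let $H(\Omega)\subset L^6(\dR^3)$ be the completion of $C_0^\infty(\Omega)$ in the norm $\|Du\|$. It equals $\mathring H^1(\Omega)$ when $\Omega$ is bounded. The form
\[
  \cE(u,v)=\int(Du:Dv+\alpha\divg u\divg v)\,dx
\]
is an equivalent inner product on $H(\Omega)$, since $\cE(u,u)=\|\curl u\|^2+(1+\alpha)\|\divg u\|^2$. Hence the Dirichlet problem
\begin{equation}\label{eq_dirichlet}
  Lu=f\ \text{ in }\Omega,\qquad f\in C_0^\infty(\Omega),\quad u\in H(\Omega),
\end{equation}
has a unique solution.

\begin{definition}
A point $O\in\partial\Omega$ is regular with respect to $L$ if every solution of \eqref{eq_dirichlet} tends to zero as $\Omega\ni x\to O$.
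\end{definition}

The harmonic capacity $\capa K$ of a compact set $K$ is the infimum of $\|D\varphi\|^2$ over $\varphi\in C_0^\infty(\dR^3)$ equal to $1$ near $K$. Minimizing sequences converge in $H(\dR^3)$ to the equilibrium potential $U$ of $K$. It satisfies $0\le U\le1$, and it is the convolution of $(4\pi|x|)^{-1}$ with a positive measure on $K$ of mass $\capa K$.

\begin{theorem}\label{thm_wiener}
Let $\alpha_-<\alpha<\alpha_+$. Then $O\in\partial\Omega$ is regular with respect to $L$ if and only if
\begin{equation}\label{eq_wiener}
  \int_0^1\capa(\bar B_\rho\setminus\Omega)\,\rho^{-2}\,d\rho=\infty.
\end{equation}
Moreover, \eqref{eq_wiener} is necessary for regularity for every $\alpha>-1$.
\end{theorem}

The proof is in Section \ref{sec_wiener}. Sufficiency follows from \eqref{eq_coercive} and an estimate of \cite{LM}. Our proof of necessity, unlike the one for higher order equations in \cite{M02}, uses no weighted positivity.

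In the last theorem, $\alpha=\infty$ stands for the Stokes system. Problem \eqref{eq_dirichlet} then means that $u$ belongs to $H_\infty(\Omega)=\{v\in H(\Omega):\divg v=0\}$ and that $\int Du:Dv\,dx=\int f\cdot v\,dx$ for all $v\in H_\infty(\Omega)$.

\begin{theorem}\label{thm_fail}
There is a finite number $\alpha^*$ with the following property. Suppose that
\[
  -1<\alpha<\alpha_*:=\frac{4\sqrt2-12}{7}\approx-0.906\qquad\text{or}\qquad\alpha^*<\alpha\le\infty.
\]
Then there are a bounded domain $\Omega$, with $O\in\partial\Omega$ satisfying \eqref{eq_wiener}, and a field $f\in C_0^\infty(\Omega)$ for which the solution of \eqref{eq_dirichlet} is unbounded in every neighborhood of $O$. For finite $\alpha$, the set $\partial\Omega\setminus\{O\}$ can be taken smooth.
\end{theorem}

In particular, the Wiener test fails for all Poisson ratios $\nu<1/2$ sufficiently close to $1/2$. The proof occupies Section \ref{sec_fail}. Its main step is to show that Stokes flow past a fixed obstacle can be arbitrarily faster, somewhere, than the flow at infinity. For scalar equations of higher order in higher dimensions, unbounded solutions were constructed by Maz'ya and Nazarov \cite{MN} and recently, for polyharmonic equations, by Li \cite{Li}.

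\begin{remark}
We obtain no numerical value for $\alpha^*$, and we do not decide whether \eqref{eq_wiener} is sufficient for $\alpha$ in $[\alpha_*,\alpha_-]$ or $[\alpha_+,\alpha^*]$.
\end{remark}

\section{Proof of Theorem \ref{thm_wpd}}\label{sec_wpd}
We reduce the weighted form to $2\times2$ blocks by spherical harmonics and the Fourier transform in $t=\log r$. This device is standard in the subject; see \cite{Eil,KMR,MM}. Put
\begin{equation}\label{eq_sk}
  s=1+\alpha,\qquad k=\frac{2s}{s+1},\qquad
  \beta=\frac{(k-1)^2\alpha^2}{4ks}=\frac{\alpha^4}{8(\alpha+1)^2(\alpha+2)}.
\end{equation}
Then $L=\curl\curl-s\grad\divg$, and $c_\alpha^{-1}r\Phi$ multiplies radial vectors by $k$ and fixes tangential ones. Condition \eqref{eq_range} reads $\beta\le3$. It defines an interval, because $\beta$ decreases from $\infty$ to $0$ on $(-1,0]$ and increases to $\infty$ on $[0,\infty)$.

Let $Y$ run through an orthonormal basis of real spherical harmonics, with $-\Delta_{S^2}Y=\Lambda Y$ and $\Lambda\in\{0,2,6,\dots\}$. Every $u\in C_0^\infty(\dR^3\setminus\{O\})$ is a sum, orthogonal on each sphere, of fields
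\begin{equation}\label{eq_mode}
  z_1(t)\,Y\omega+z_2(t)\,D_\omega Y+z_3(t)\,\omega\times D_\omega Y,
\end{equation}
where $D_\omega$ is the gradient on $S^2$.

\begin{lemma}\label{lem_symbol}
With $\hat z_j(\xi)$ the unitary Fourier transform of $z_j$,
\[
  \int Lu\cdot\Phi u\,dx=c_\alpha\sum_Y\int_{\dR}\bigl[q_\alpha(\hat z_1,\hat z_2)+\Lambda(\Lambda+\xi^2)|\hat z_3|^2\bigr]\,d\xi,
\]
where
\begin{align*}
  q_\alpha(z_1,z_2)&=k\bigl(\Lambda+s(\xi^2+2)\bigr)|z_1|^2+\Lambda(\xi^2+s\Lambda)|z_2|^2\\
  &\quad+\Lambda\operatorname{Re}\bigl[\bigl(i(k+1)\alpha\xi-4s\bigr)\bar z_1z_2\bigr].
\end{align*}
For $\Lambda\ge2$, the Hermitian form $q_\alpha$ in the variables $(z_1,\sqrt\Lambda z_2)$ has determinant $ksP_\beta$, where
\[
  P_\beta=\xi^4+\bigl(2+(2-\beta)\Lambda\bigr)\xi^2+\Lambda(\Lambda-2).
\]
\end{lemma}

\begin{proof}
Write $\lambda=d/dt$, and denote the field \eqref{eq_mode} by $u=(z_1,z_2,z_3)$. In spherical coordinates,
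\begin{gather*}
  r\divg u=\bigl((\lambda+2)z_1-\Lambda z_2\bigr)Y,\qquad r\grad(z(t)Y)=(\lambda z,z,0),\\
  r\curl u=\bigl(-\Lambda z_3,\,-(\lambda+1)z_3,\,(\lambda+1)z_2-z_1\bigr).
\end{gather*}
Consequently the three components of $r^2Lu$ are
\begin{gather*}
  [\Lambda-s(\lambda-1)(\lambda+2)]z_1+\Lambda(\alpha\lambda-s-1)z_2,\\
  -(\alpha\lambda+2s)z_1+[s\Lambda-\lambda(\lambda+1)]z_2,\qquad[\Lambda-\lambda(\lambda+1)]z_3.
\end{gather*}
Since $dx=r^3\,dt\,d\omega$, we have to multiply them by $kz_1$, $\Lambda z_2$, $\Lambda z_3$ and integrate in $t$. Plancherel's theorem and the identity $k(s+1)=2s$ give the first assertion. The determinant is
\[
  k\bigl(\Lambda+s(\xi^2+2)\bigr)(\xi^2+s\Lambda)-\tfrac14\Lambda(k+1)^2\alpha^2\xi^2-4s^2\Lambda.
\]
It equals $ksP_\beta$, because $4s^2=2ks(s+1)$ and $k(1+s^2)-\frac14(k+1)^2\alpha^2=ks(2-\beta)$.
\end{proof}

\begin{proofof}{Theorem \ref{thm_wpd}}
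For $\Lambda=2$ we have $P_\beta=\xi^2(\xi^2+6-2\beta)$. If $\beta>3$, then $q_\alpha(z_1^0,z_2^0)<0$ for some small $\xi_0>0$ and some $z^0\in\mathbb C^2$. Take $z_3=0$ and $z_j(t)=\chi(t/T)\operatorname{Re}(z_j^0e^{i\xi_0t})$ for $j=1,2$, with $0\ne\chi\in C_0^\infty(\dR)$ real. For large $T$ the weighted integral is negative.

Now let $\beta\le3$. For $\Lambda=0$ the form is $ks(\xi^2+2)|z_1|^2$. For $\Lambda\ge2$,
\[
  P_3=\xi^4-(\Lambda-2)\xi^2+\Lambda(\Lambda-2)\ge0,
\]
since $(\Lambda-2)^2\le4\Lambda(\Lambda-2)$. As $P_\beta$ is affine in $\beta$, it follows that $P_\beta\ge(1-\beta/3)P_0\ge0$. The diagonal entries of $q_\alpha$ are positive, so $q_\alpha\ge0$. This proves the first assertion.

Suppose that $\beta<3$. We claim that $q_\alpha\asymp q_0$, with constants depending only on $\alpha$. This is clear for $\Lambda=0$. If $\Lambda\ge2$ and $\xi^2+\Lambda\ge3$, then
\[
  P_0=(\xi^2+\Lambda)^2+2\xi^2-2\Lambda\ge\tfrac13(\xi^2+\Lambda)^2,
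\]
while the traces of $q_\alpha$ and $q_0$ are $O(\xi^2+\Lambda)$. So all eigenvalues of both forms are comparable to $\xi^2+\Lambda$. In the remaining case $\Lambda=2$, $|\xi|\le1$, completing the square gives
\[
  q_\alpha=(4s+ks\xi^2)\bigl|z_1-(1+O(|\xi|))z_2\bigr|^2+\frac{2ksP_\beta}{4s+ks\xi^2}|z_2|^2\asymp|z_1-z_2|^2+\xi^2|z_2|^2,
\]
and the same holds for $q_0$. The claim follows. For $\alpha=0$ the weighted integral equals $(4\pi)^{-1}\int|Du|^2r^{-1}dx$, so \eqref{eq_coercive} holds for $u\in C_0^\infty(\dR^3\setminus\{O\})$.

For general $u\in C_0^\infty(\dR^3)$, let $v$ be $u$ minus its spherical means. By \cite[Lemma 2.2]{LM}, with summation over repeated indices,
\begin{align*}
  \int Lu\cdot\Phi u\,dx-\frac12|u(O)|^2&=\frac\alpha2\int(v_jD_lv_l-v_lD_lv_j)D_i\Phi_{ij}\,dx\\
  &\quad+\int(D_lu_iD_lu_j+\alpha D_lu_lD_iu_j)\Phi_{ij}\,dx.
\end{align*}
By the Poincar\'{e} inequality on spheres, the right side is continuous in the norm $(\int|Du|^2r^{-1}dx)^{1/2}$. Logarithmic cutoffs show that $C_0^\infty(\dR^3\setminus\{O\})$ is dense in $C_0^\infty(\dR^3)$ in this norm. Hence \eqref{eq_coercive} holds in general.
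\end{proofof}

\section{Proof of Theorem \ref{thm_wiener}}\label{sec_wiener}
For the rest of the paper, fix a smooth nonincreasing function $\eta$ on $\dR$ with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Put $\eta_\rho(x)=\eta(3|x|/\rho)$.

The matrix $Z_\rho=L((1-\eta_\rho)\Phi)=\rho^{-3}Z_1(\cdot/\rho)$ belongs to $C_0^\infty(B_\rho)$ and has integral $I$. For $u\in H(\Omega)$ set
\[
  \mu(\rho)=\int Z_\rho^Tu\,dx,\qquad E(\rho)=\rho^{-1/2}\|Du\|_{L^2(B_\rho)},\qquad\gamma(\rho)=\rho^{-1}\capa(\bar B_\rho\setminus\Omega).
\]
The advantage of the average $\mu$ is that its increments are bounded by a product of two small quantities.

\begin{lemma}\label{lem_step}
Let $\alpha>-1$. There are $\tau\in(0,1/2)$ and $C$, depending only on $\alpha$, such that if $u\in H(\Omega)$ and $Lu=0$ in $\Omega\cap B_\rho$, then
\begin{align}
  |\mu(\tau\rho)-\mu(\rho)|&\le C\gamma(\rho)^{1/2}E(\rho),\label{eq_step1}\\
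  E(\tau\rho)&\le\tfrac14E(\rho)+C\gamma(\rho)^{1/2}\bigl(|\mu(\rho)|+E(\rho)\bigr).\label{eq_step2}
\end{align}
\end{lemma}

\begin{proof}
By scaling we take $\rho=1$, and we omit this argument. Let $U$ be the equilibrium potential of $\bar B_1\setminus\Omega$, so that $\|DU\|+\|U\|_{L^6}\le C\gamma^{1/2}$. If $\psi\in H^2(B_1)\cap H(B_1)$, then $(1-U)\psi\in H(\Omega\cap B_1)$. Since $H^2(B_1)$ embeds in $L^\infty\cap W^{1,3}$,
\begin{equation}\label{eq_dual}
  |\cE(u,\psi)|=|\cE(u,U\psi)|\le C\gamma^{1/2}E\,\|\psi\|_{H^2(B_1)}.
\end{equation}
Taking for $\psi$ the columns of $(\eta_1-\eta_\tau)\Phi$ gives \eqref{eq_step1} for any fixed $\tau$.

Let $v$ be the $\cE$-orthogonal projection of $u$ on $H(B_1)$, and let $h=u-v$. Then $\|Dv\|\le CE$ and $Lh=0$ in $B_1$. Interior estimates and the Poincar\'{e} inequality give
\[
  |Dh|\le CE,\qquad|h|\le C(|\mu|+E)\qquad\text{in }B_{3/4}.
\]
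Let $\psi\in H(B_1)$ solve $L\psi=v$. Then $\|\psi\|_{H^2(B_1)}\le C\|v\|$ and $\|v\|^2=\cE(u,\psi)$, so \eqref{eq_dual} yields $\|v\|\le C\gamma^{1/2}E$.

Put $z=v+Uh=u-(1-U)h$, and take $\chi\in C_0^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. Then $\chi^2z\in H(\Omega\cap B_1)$, and hence $\cE(z,\chi^2z)=\cE(Uh,\chi^2z)$. Moving one factor $\chi$ across the form and using coercivity, we obtain
\[
  \|D(\chi z)\|\le C\bigl(\|z\|_{L^2(B_{3/4})}+\|D(Uh)\|_{L^2(B_{3/4})}\bigr)\le C\gamma^{1/2}(|\mu|+E).
\]
The same bound follows for $\|Dv\|_{L^2(B_{1/2})}$. Thus
\[
  E(\tau)\le C\tau E+C\tau^{-1/2}\gamma^{1/2}(|\mu|+E)
\]
with $C$ independent of $\tau$, and a small $\tau$ gives \eqref{eq_step2}.
\end{proof}

The next lemma provides a solution with which to start the iteration.

\begin{lemma}\label{lem_start}
If $\gamma(3\rho)$ is sufficiently small, there is $f\in C_0^\infty(\Omega\setminus\bar B_\rho)$ for which the solution of \eqref{eq_dirichlet} satisfies $E(\rho)<1/2<|\mu(\rho)|$.
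\end{lemma}

\begin{proof}
Let $U$ be the equilibrium potential of $\bar B_{3\rho}\setminus\Omega$, and let $\chi\in C_0^\infty(B_{3\rho})$ equal $1$ on $B_{2\rho}$. Then $\varphi=\chi(1-U)e_1\in H(\Omega)$. Let $v$ be the projection of $\varphi$ on $H(\Omega\cap B_{2\rho})$, so that $\|Dv\|\le C\|DU\|$. Put $u^0=\varphi-v$. In $B_{2\rho}$ we have $u^0=e_1-Ue_1-v$. By Sobolev's inequality, $u^0$ satisfies
\[
  E(\rho)+|\mu(\rho)-e_1|\le C\gamma(3\rho)^{1/2}.
\]
It remains to show that $u^0$ lies in the closure in $H(\Omega)$ of the solutions with $f\in C_0^\infty(\Omega\setminus\bar B_\rho)$. An element of $H(\Omega)$ that is orthogonal to all these solutions vanishes a.e.\ outside $\bar B_\rho$. It therefore belongs to $H(\Omega\cap B_{2\rho})$ and is orthogonal to $u^0$, as required.
\end{proof}

\begin{proofof}{Theorem \ref{thm_wiener}}
We begin with sufficiency. The following is deduced from \eqref{eq_coercive} in \cite[Lemma 3.5]{LM}. If $u\in\mathring H^1(\Omega)$ and $Lu=0$ in $\Omega\cap B_{2R}$, then for $0<\rho<R$,
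\[
  \sup_{\Omega\cap B_\rho}|u|^2\le c_1R^{-3}\|u\|_{L^2(B_{2R})}^2\exp\Bigl[-c_2\int_\rho^R\capa(\bar B_r\setminus\Omega)r^{-2}\,dr\Bigr],
\]
with $c_1,c_2>0$ independent of $\rho$. By Theorem \ref{thm_wpd}, this estimate holds for $\alpha_-<\alpha<\alpha_+$. Apply it, with $R$ small, to $\eta_1u$, where $u$ solves \eqref{eq_dirichlet}. It shows that \eqref{eq_wiener} implies regularity.

Now let $\alpha>-1$ and suppose that the integral in \eqref{eq_wiener} converges. Since $\gamma(\rho)\le2\int_\rho^{2\rho}\capa(\bar B_r\setminus\Omega)r^{-2}dr$, both $\gamma(3\rho)$ and $\delta^2:=\sum_{j\ge0}\gamma(\tau^j\rho)$ tend to zero with $\rho$. Fix a small $\rho$, and take the solution $u$ given by Lemma \ref{lem_start}. Write $\mu_j,E_j,\gamma_j$ for the values at $\tau^j\rho$, and put $M_m=\max_{j\le m}|\mu_j|$.

By \eqref{eq_step2}, $E_{j+1}\le\frac12E_j+C\gamma_j^{1/2}|\mu_j|$. Hence $(\sum_{j\le m}E_j^2)^{1/2}\le2E_0+C\delta M_m$. By \eqref{eq_step1} and the Cauchy--Schwarz inequality,
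\[
  \sum_{j\le m}|\mu_{j+1}-\mu_j|\le C\delta(E_0+\delta M_m).
\]
Recall that $E_0<|\mu_0|$. For small $\delta$ we get first $M_m\le2|\mu_0|$, and then $|\mu_j|\ge|\mu_0|/2>1/4$ for all $j$. If $O$ were regular, $\mu_j$ would tend to zero. So $O$ is not regular.
\end{proofof}

\section{Proof of Theorem \ref{thm_fail}}\label{sec_fail}
In this section $-1<\alpha\le\infty$. We write $H_\alpha=H$ for finite $\alpha$, and $\cE(u,v)=\int Du:Dv\,dx$ for $\alpha=\infty$. In all cases solutions of the homogeneous system are biharmonic. For them, weak convergence in $L^2_{\rm loc}$ therefore implies locally uniform convergence.

We say that $u$ vanishes on a compact set $K$ if $\chi u\in H(\dR^3\setminus K)$ for all $\chi\in C_0^\infty(\dR^3)$. For $e\in\dR^3$, let $\mathcal A_\alpha(K,e)$ consist of the fields in $e+H_\alpha(\dR^3)$ that vanish on $K$. This class is a translate of $H_\alpha(\dR^3\setminus K)$, and it contains $e-\frac12\curl(\eta_\rho\,e\times x)$ for large $\rho$. The \emph{flow past $K$}, denoted by $u_{K,e}$, is the unique element of the class that is $\cE$-orthogonal to $H_\alpha(\dR^3\setminus K)$. It minimizes $\cE(u,u)$ in the class.

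We first show that a single violation of the maximum principle by a flow is enough. The corresponding statement for the polyharmonic equation is due to Li \cite[Lemma 4.3]{Li}. For vector fields we also need the invariance of the system under rotations.

\begin{lemma}\label{lem_glue}
Suppose that $|u_{K,e}(x_0)|>|e|=1$ for some compact set $K$ and some $x_0\notin K$. Then the conclusion of Theorem \ref{thm_fail} holds for this $\alpha$.
\end{lemma}

\begin{proof}
Translate so that $x_0=O$. For finite $\alpha$ we may assume that $K$ has smooth boundary. Indeed, if smooth compact neighborhoods $K^m$ decrease to $K$, then the classes $\mathcal A_\alpha(K^m,e)$ increase and have dense union in $\mathcal A_\alpha(K,e)$, so the flows converge. For every $\alpha$, the flow is zero in the bounded components of $\dR^3\setminus K$, and adding these to $K$ does not change it. So we may also assume that $\dR^3\setminus K$ is connected. Clearly $\capa K>0$. Fix $q$ with $1<q<|u_{K,e}(O)|$.

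Let $G\ni O$ be a bounded domain, and let $u$ solve \eqref{eq_dirichlet} in $G$, with $f=0$ near $O$ and $u(O)\ne0$. Let $K'$ be the image of $K$ under a rotation taking $e$ to $u(O)/|u(O)|$. Let $u^\epsilon$ be the solution in $G\setminus\epsilon K'$ with the same $f$; it is the projection of $u$ on $H_\alpha(G\setminus\epsilon K')$. We claim that, as $\epsilon\to0$,
\begin{equation}\label{eq_insert}
  \|D(u-u^\epsilon)\|^2=O(\epsilon),\qquad|u^\epsilon(O)|\to|u(O)|\,|u_{K,e}(O)|.
\end{equation}
For the first relation, compare $u^\epsilon$ with $u-\eta_{C\epsilon}u$, where $C$ is large. If $\alpha=\infty$, use instead $u-\curl(\eta_{C\epsilon}A)$, where $A$ is a smooth vector potential of $u$ near $O$ with $A(O)=0$.

It follows that the fields $(u-u^\epsilon)(\epsilon x)$ are bounded in $H(\dR^3)$. Any weak limit of $u^\epsilon(\epsilon x)$ in $H^1_{\rm loc}$ thus lies in $\mathcal A_\alpha(K',u(O))$. It is orthogonal to the compactly supported elements of $H_\alpha(\dR^3\setminus K')$. These are dense, as one sees by cutting off at a large radius and, if $\alpha=\infty$, correcting the divergence with Bogovskii's operator in an annulus. So the limit is $u_{K',u(O)}$, which proves \eqref{eq_insert}.

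Let $\Omega_0=B_1$. Take a divergence free $u_0\in C_0^\infty(B_1)$ equal to $e$ on $B_{1/2}$, and put $f=-\Delta u_0$. Suppose that $\Omega_j\ni O$ has been constructed, and that the solution $u_j$ in $\Omega_j$ satisfies $|u_j(O)|\ge q^j$. Choose a point $p_j$ with
\[
  0<|p_j|<2^{-j-1},\qquad\bar B_{2|p_j|}\subset\Omega_j,\qquad|u_j(p_j)|\ge q^j/2.
\]
By \eqref{eq_insert}, there is a rotated copy $K_j\subset B_{|p_j|/2}$ of some $\epsilon_jK$ such that the solution $u_{j+1}$ in $\Omega_{j+1}=\Omega_j\setminus K_j$ satisfies
\[
  |u_{j+1}(O)|\ge q^{j+1},\qquad|u_{j+1}(p_i)-u_j(p_i)|\le2^{-j}\quad(i\le j).
\]

Set $\Omega=B_1\setminus(\{O\}\cup\bigcup_jK_j)$. This open set is connected, because the spheres $|x|=|p_j|$ lie in $\Omega$ and separate the sets $K_j$, each of which has connected complement. If $v\in\bigcap_jH(\Omega_j)$, then $(1-\eta_\rho)v\in H(\Omega)$, and these fields tend to $v$ as $\rho\to0$ by Hardy's inequality. Hence $\bigcap_jH_\alpha(\Omega_j)=H_\alpha(\Omega)$. The $u_j$ are the projections of $u_0$ on the spaces $H_\alpha(\Omega_j)$, so they converge to the solution $u$ in $\Omega$. Thus $|u(p_i)|\ge q^i/2-2\to\infty$.

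Finally, if $K\subset B_d$, each interval $(d\epsilon_j,2d\epsilon_j)$ contributes at least $(2d)^{-1}\capa K$ to the Wiener integral. Since $\epsilon_j\to0$, \eqref{eq_wiener} holds.
\end{proof}

Both of our obstacles are built from plane sets. For these, the flow in the normal direction is given by a classical formula of Boussinesq--Papkovich--Neuber type.

\begin{lemma}\label{lem_plane}
Let $F\subset\{x_3=0\}$ be compact, with equilibrium potential $U$, and let $w=1-U$. Then
\[
  u_{F,e_3}=we_3-\kappa x_3Dw,\qquad\kappa=\frac{\alpha}{\alpha+2}\quad(\kappa=1\text{ if }\alpha=\infty).
\]
\end{lemma}

\begin{proof}
Interior estimates on Whitney cubes of $\{x_3\ne0\}$ give $\|x_3D^2w\|\le C\|Dw\|$. So $v=x_3Dw$ satisfies $Dv\in L^2$ and $v/x_3\in L^2$ in both half-spaces. Cutting off near the plane and near infinity shows that $v\in H(\{x_3\ne0\})$. Off $F$, the field $u=we_3-\kappa v$ satisfies
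\[
  \divg u=(1-\kappa)D_3w,\qquad\Delta u=-2\kappa\grad D_3w.
\]
Thus $u\in\mathcal A_\alpha(F,e_3)$. For finite $\alpha$ we get $Lu=0$ off $F$, since $\alpha(1-\kappa)=2\kappa$. For $\alpha=\infty$ we get $\cE(u,\psi)=-2\int D_3w\divg\psi\,dx$ for $\psi\in C_0^\infty(\dR^3\setminus F)$, and by density for $\psi\in H(\dR^3\setminus F)$. The required orthogonality follows in both cases.
\end{proof}

For $\alpha$ near $-1$, a thin strip placed obliquely to the flow will do.

\begin{lemma}\label{lem_strip}
If $-1<\alpha<\alpha_*$, the hypothesis of Lemma \ref{lem_glue} is satisfied.
\end{lemma}

\begin{proof}
In the notation \eqref{eq_sk}, the assumption means that $1/k>3+2\sqrt2$. Let $F_\delta=[-1,1]\times[-\delta,\delta]\times\{0\}$ have equilibrium potential $U$ and capacity $\Gamma_\delta$. Put $I_\delta=\|D_1U\|^2$. Testing the capacity of $2F_{\delta/2}$ with $U(x_1/2,x_2,x_3)$ gives
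\[
  \Gamma_{\delta/2}\le\Gamma_\delta-\tfrac34I_\delta.
\]
The uniform probability measure on $F_\delta$ has Newtonian energy $O(\log(1/\delta))$, so $\Gamma_\delta\ge c/\log(1/\delta)$ for small $\delta$. Thus $\Gamma_\delta$ cannot decay like a power of $\delta$, and $\liminf_{\delta\to0}I_\delta/\Gamma_\delta=0$.

Let $V_e=e-u_{F_\delta,e}$. The distribution $LV_e$ is supported in $F_\delta$; denote its integral by $Me$. Then
\[
  V_e(x)=(\Phi*LV_e)(x)=\Phi(x)Me+O(|x|^{-2}),\qquad e\cdot Me=\cE(V_e,V_e).
\]
The matrix $M$ is diagonal, by the reflection symmetries of $F_\delta$. Lemma \ref{lem_plane} gives $V_{e_3}\sim\Gamma_\delta(4\pi r)^{-1}(e_3+\kappa\omega_3\omega)$ at infinity. Since $4\pi c_\alpha=1/k$, this means that $M_{33}=k\Gamma_\delta$. Next, $V=V_{e_1}$ satisfies $V-Ue_1\in H(\dR^3\setminus F_\delta)$, and so
\begin{align*}
  \Gamma_\delta=\int DV:D(Ue_1)\,dx&=\int\bigl(\curl V\cdot\curl(Ue_1)+\divg V\,D_1U\bigr)\,dx\\
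  &\le M_{11}^{1/2}(\Gamma_\delta+I_\delta/s)^{1/2}.
\end{align*}
We can therefore fix $\delta$ such that $M_{11}/M_{33}>3+2\sqrt2$.

The matrix $\operatorname{diag}(m,1)$ turns the vector $(1,\sqrt m)$ through an angle with cosine $2\sqrt m/(1+m)$. This angle lies in $(\pi/4,\pi/2)$ when $m>3+2\sqrt2$. Choose a unit vector $e$ in the $(x_1,x_3)$-plane that $M$ turns through such an angle. For $\omega$ in the same plane, the restriction of $\Phi(\omega)$ to the plane has eigenvalue ratio $1/k>3+2\sqrt2$. Rotating $\omega$, and reflecting it in the line $\dR e$ if necessary, we make $\Phi(\omega)$ turn $e$ through an angle in $(\pi/4,\pi/2)$ in the opposite direction. Then $\Phi(\omega)e\cdot Me<0$, and for large $r$,
\[
  e\cdot u_{F_\delta,e}(r\omega)=1-r^{-1}\Phi(\omega)e\cdot Me+O(r^{-2})>1.\qedhere
\]
\end{proof}

We turn to the Stokes system. The obstacle will be a thin plane tree with many tips, behind which the pressure is very low. A network of tubes joins the tips to one narrow opening, and their combined suction draws fluid through it at high speed.

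For a large integer $n$, put
\begin{equation}\label{eq_scales}
  N=2^n,\quad\theta=N^{-1/12},\quad a=\theta^{22},\quad\ell=4^{-n}=\theta^{24},\quad b=\theta^{25},\quad R=\theta^{26}.
\end{equation}
From now on, constants are independent of $n$, and $t$ denotes the coordinate $x_2$. The branches of the tree are the graphs of the $N$ functions
\[
  g_\sigma(t)=\sum_{j=1}^n\sigma_j4^{-j}\eta(4^jt),\qquad\sigma\in\{-1,1\}^n.
\]
They have the following properties.
\begin{itemize}
\item[(G1)] $g_\sigma$ is constant for $t\le\ell$ and zero for $t\ge1/2$. Also $|g_\sigma'|\le C$ and $|g_\sigma''|\le C(\ell+|t|)^{-1}$.
\item[(G2)] On $[\tau,\infty)$, where $\tau>0$, $g_\sigma$ depends only on the $\sigma_j$ with $4^{-j}>\tau/2$.
\item[(G3)] If $\sigma_j\ne\sigma_j'$, then $|g_\sigma(0)-g_{\sigma'}(0)|\ge4^{-j}$.
\end{itemize}
For $0<\epsilon<1/4$, define
\[
  F=\bigcup_\sigma\bigl\{(x_1,t,0):0\le t\le2,\ |x_1-g_\sigma(t)|\le\epsilon t\bigr\},\qquad z_\sigma=(g_\sigma(0),b,0).
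\]
Let $w$ be as in Lemma \ref{lem_plane}. Derivatives of $w$ on $F$ are taken from the side $x_3>0$.

\begin{lemma}\label{lem_tip}
There are $\epsilon,c>0$, independent of $n$, such that $D_3w(z_\sigma)\ge c\,b^{-99/100}$ for all $\sigma$.
\end{lemma}

\begin{proof}
In this proof the constants are also independent of $\epsilon$, and balls are centered at $z=z_\sigma$. Put $\delta=1/\log(1/\epsilon)$. We first show that
\begin{equation}\label{eq_thin}
  \capa(F\cap\bar B_\rho)\le C\delta\rho,\qquad\rho\ge b.
\end{equation}
Apart from finitely many points, $F\cap\bar B_\rho$ is covered by the layers $\tau/2\le t\le\tau$, where $\tau=2^{1-i}\rho$ and $i\ge0$. If the strip with index $\sigma'$ meets $\bar B_\rho$, then $|g_{\sigma'}(0)-g_\sigma(0)|\le C\rho$. By (G2) and (G3), these strips have at most $C(\rho/\tau)^{1/2}$ distinct intersections with a given layer. The bi-Lipschitz shear $x_1\mapsto x_1-g_{\sigma'}(t)$ maps such an intersection into a cylinder of length $\tau$ and radius $\epsilon\tau$, so its capacity is at most $C\delta\tau$. Summation over the layers gives \eqref{eq_thin}.

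Let $m(\rho)$ be the mean of $w$ over $\partial B_\rho$. Since $w$ is nonnegative and subharmonic, $w\le C_1m(2\rho)$ on $\bar B_\rho$. Let $h$ be the harmonic function in $B_\rho$ with boundary values $w$, and let $U_\rho$ be the equilibrium potential of $F\cap\bar B_\rho$. The maximum principle in $B_\rho\setminus F$ gives
\[
  w\ge h-C_1m(2\rho)U_\rho.
\]
The mean of $U_\rho$ over $\partial B_{\rho/2}$ is at most $(2\pi\rho)^{-1}\capa(F\cap\bar B_\rho)$. So is its value at $z+\rho e_3/2$, because $F$ lies in the plane $x_3=0$. The mean value theorem and Harnack's inequality for $h$ now give, for $\rho\ge b$,
\begin{equation}\label{eq_means}
  m(\rho/2)\ge m(\rho)-C\delta m(2\rho),\qquad w(z+\rho e_3/2)\ge c\,m(\rho)-C\delta m(2\rho).
\end{equation}

Since $\capa F\le C\delta$, we have $1-C\delta\le m(\rho)\le1$ for $\rho\ge1$. If $m(2\rho)\le2m(\rho)$, the first inequality in \eqref{eq_means} gives $m(\rho/2)\ge(1-2C\delta)m(\rho)$. For small $\delta$, downward induction therefore shows that $m(\rho)\ge2^{-1/100}m(2\rho)$ for all $\rho=2^jb$, $j\ge0$. Hence $m(b)\ge cb^{1/100}$, and the second inequality gives $w(z+be_3/2)\ge cb^{1/100}$.

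In the upper half-space $w$ is the Poisson integral of a nonnegative function, so $w(z+x_3e_3)/x_3$ is nonincreasing in $x_3$. Its limit as $x_3\to0$ is $D_3w(z)$, and the lemma follows.
\end{proof}

We fix this $\epsilon$ and allow constants to depend on it. For $0<t\le3/2$, the set $F$ contains a disc of radius $2c_0t$ about $(g_\sigma(t),t,0)$, with $c_0>0$ fixed. Since $0\le w\le1$, odd reflection in this disc shows that
\begin{equation}\label{eq_w}
  |D^jw|\le C_jt^{-j}\quad\text{in the upper half of the ball of radius $c_0t$ about }(g_\sigma(t),t,0).
\end{equation}

We now add the tubes. The function
\[
  r_0(t)=\min\Bigl\{R+\dist(t,[b,\ell]),\ \theta^{3/2}\sqrt{\ell(\ell+|t|)},\ a+|t-1|\Bigr\},\qquad t\in\dR,
\]
is positive and $1$-Lipschitz, and it equals $R$ on $[b,\ell]$. A partition of unity at the scale $r_0$ gives a smooth function $r(t)\asymp r_0(t)$ with $r=R$ on $[b,\ell]$ and $|r'|+|rr''|\le C$. Henceforth $r$ denotes this function. Put
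\[
  y_1=\frac{x_1-g_\sigma(t)}{r(t)},\quad y_2=\frac{x_3}{r(t)}-2,\qquad T_\sigma=\{x:|y|<1\},\qquad T=\bigcup_\sigma T_\sigma.
\]
The obstacle is the compact set
\[
  K=F\cup W,\qquad W=\partial T\cap\{b\le t\le1\}.
\]
The open set $T$ does not meet $K$, and $W\subset\{x_3>0\}$. In the slab $S=\{b<t<\ell\}$ the $T_\sigma$ are disjoint circular cylinders of radius $R$. For $|t-1|\le a$ they all coincide and have radius comparable to $a$.

Let $u=u_{K,e_3}$ and $u^F=u_{F,e_3}=we_3-x_3Dw$ be the flows for $\alpha=\infty$. The tubes lie where $Du^F$ is small, so they disturb $u^F$ very little in energy.

\begin{lemma}\label{lem_energy}
For large $n$, $\|D(u-u^F)\|^2\le C\theta^{17}$.
\end{lemma}

\begin{proof}
Every $v\in\mathcal A_\infty(K,e_3)$ belongs to $\mathcal A_\infty(F,e_3)$, and so $\|Dv\|^2=\|Du^F\|^2+\|D(v-u^F)\|^2$. Thus $u$ minimizes $\|D(v-u^F)\|$ in $\mathcal A_\infty(K,e_3)$, and it suffices to find one $v$ that obeys the bound.

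Let $d$ be the regularized distance \cite[Chapter VI]{Stein} to the union of the curves $(g_\sigma(t),t,0)$, $t\in\dR$. It is comparable to the distance and satisfies $|D^jd|\le C_jd^{1-j}$. Choose $C_0$ so that $d<C_0r(t)$ on $\bar T$. Choose a smooth $\chi_0(t)$, equal to $1$ near $[b,1]$ and supported in $[b-R,1+a]$, with $|\chi_0^{(j)}|\le Cr^{-j}$ for $j\le2$. Then
\[
  \chi=\chi_0(t)\,\eta\bigl(d/(C_0r(t))\bigr)
\]
equals $1$ near $W$, and $|D^j\chi|\le Cr^{-j}$ for $j\le2$. The section of its support at level $t$ is covered by discs of radius $Cr(t)$ about the points $(g_\sigma(t),t,0)$. By (G2), there are at most $\min\{N,Ct^{-1/2}\}$ such points. Since $r(t)\le C\theta t$ on $[b-R,1+a]$, estimate \eqref{eq_w} applies on the upper halves of these discs when $n$ is large.

On the half-balls in \eqref{eq_w}, define
\[
  A(x)=\int_0^{x_3}(u_2^F,-u_1^F,0)(x_1,x_2,\tau)\,d\tau.
\]
Then $\curl A=u^F$, because $\divg u^F=0$ and $u_3^F=0$ on the flat part of the boundary. For $i=1,2$ we have $u_i^F=-x_3D_iw$, and all tangential derivatives of $w$ vanish on the flat part. So \eqref{eq_w} gives $|D^jA|\le Cx_3^{3-j}t^{-2}$ for $j\le2$.

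Extend $\chi A$ by zero to $\{x_3\le0\}$. Then $v=u^F-\curl(\chi A)$ belongs to $\mathcal A_\infty(K,e_3)$, and $|D(v-u^F)|\le Crt^{-2}$ on the support of $\chi$. Using $r\le CR$ on $[b-R,\ell]$ and $r\le C\theta^{3/2}\sqrt{\ell t}$ for $t\ge\ell$, we get
\begin{align*}
  \|D(v-u^F)\|^2&\le C\int_{b-R}^{1+a}\min\{N,t^{-1/2}\}\,r^4t^{-4}\,dt\\
  &\le C\bigl(NR^4b^{-3}+\theta^6\ell^{1/2}\bigr)=C(\theta^{17}+\theta^{18}).\qedhere
\end{align*}
\end{proof}

Next we construct a test field that coincides with Poiseuille flow in the cylinders. Let $\phi(y)=\frac2\pi(1-|y|^2)_+$, so that $\int_{\dR^2}\phi\,dy=1$.

\begin{lemma}\label{lem_test}
There is $\zeta\in H_\infty(T)$ such that $\zeta=N^{-1}R^{-2}\phi(y)e_2$ in each $T_\sigma\cap S$ and
\[
  \int_{\dR^3\setminus S}|D\zeta|^2\,dx\le C\theta^{-66}.
\]
\end{lemma}

\begin{proof}
The field $\zeta_\sigma=\phi(y)\,Dy_2\times Dy_1$ is locally Lipschitz, divergence free, and zero outside $T_\sigma$. In $S$ it equals $R^{-2}\phi(y)e_2$. Since $r\le C(\ell+|t|)$, property (G1) and the bounds on $r',r''$ give $|\zeta_\sigma|\le Cr^{-2}$ and $|D\zeta_\sigma|\le Cr^{-3}$. As $r$ grows like $|t|^{1/2}$ at infinity, cutting off in $t$ shows that $\zeta_\sigma\in H(T_\sigma)$. Put $\zeta=N^{-1}\sum_\sigma\zeta_\sigma$.

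If $T_\sigma$ and $T_{\sigma'}$ meet at level $t$, then $|g_\sigma(0)-g_{\sigma'}(0)|\le C(\ell+|t|)$. By (G3), a point at level $t$ therefore lies in at most $CN(\ell+|t|)^{1/2}$ tubes. The Cauchy--Schwarz inequality gives
\[
  \int_{\dR^3\setminus S}|D\zeta|^2\,dx\le C\int_{\dR\setminus[b,\ell]}(\ell+|t|)^{1/2}r_0(t)^{-4}\,dt.
\]
The three entries in the definition of $r_0$ contribute at most constant multiples of $\ell^{1/2}R^{-3}$, $\theta^{-6}\ell^{-5/2}$ and $a^{-3}$, respectively. By \eqref{eq_scales}, each of these equals $\theta^{-66}$.
\end{proof}

\begin{lemma}\label{lem_fast}
For large $n$, the Stokes flow $u=u_{K,e_3}$ satisfies $\|u\|_{L^\infty}\ge c\,\theta^{-3/4}$.
\end{lemma}

\begin{proof}
Let $\psi\in C_0^\infty(b,1)$. Locally, $u$ is an $H^1$ limit of smooth fields that vanish near $W$. Hence $\psi(t)\mathbf 1_Tu$ is a compactly supported $H^1$ field with divergence $\psi'(t)\mathbf 1_Tu_2$, and the integral of this divergence is zero. It follows that the flux
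\[
  Q=\int_{T\cap\{x_2=t\}}u_2\,dx_1dx_3
\]
has the same value for almost all $t\in(b,1)$. Taking $t\in(1-a,1)$ gives
\begin{equation}\label{eq_throat}
  |Q|\le Ca^2\|u\|_{L^\infty}.
\end{equation}

Write $\Delta'=D_1^2+D_3^2$. In each cylinder $T_\sigma\cap S$ we have $-\Delta'\zeta_2=8/(\pi NR^4)$, and $u$ has zero trace on the lateral surface. Integrating by parts in the cross sections, we obtain
\begin{equation}\label{eq_flux}
  \int_SDu:D\zeta\,dx=\frac{8(\ell-b)}{\pi NR^4}\,Q.
\end{equation}

For $u^F$ we integrate by parts the other way, using that $\zeta$ vanishes on the lateral surfaces. Since $u_2^F=-x_3D_2w$, we have $-\Delta'u_2^F=D_2\Pi$, where $\Pi=2D_3w-x_3D_2^2w$. By \eqref{eq_w}, $\Pi=O(\ell^{-1})$ on the end $t=\ell$ of $T_\sigma\cap S$, and $\Pi=2D_3w(z_\sigma)+O(Rb^{-2})$ on the end $t=b$. Here $\ell^{-1}=Rb^{-2}=\theta^{-24}$. By Lemma \ref{lem_tip}, for large $n$,
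\begin{equation}\label{eq_drop}
  \int_SDu^F:D\zeta\,dx=\int_S\zeta_2D_2\Pi\,dx=-\frac2N\sum_\sigma D_3w(z_\sigma)+O(\theta^{-24})\le-c\,\theta^{-99/4}.
\end{equation}

Both $u$ and $u^F$ are $\cE$-orthogonal to $\zeta$, because $T$ does not meet $K$. By Lemmas \ref{lem_energy} and \ref{lem_test},
\[
  \Bigl|\int_SD(u-u^F):D\zeta\,dx\Bigr|=\Bigl|\int_{\dR^3\setminus S}D(u-u^F):D\zeta\,dx\Bigr|\le C\theta^{(17-66)/2}=C\theta^{-98/4}.
\]
This is of smaller order than \eqref{eq_drop}. Since $\ell/(NR^4)=\theta^{-68}$, identity \eqref{eq_flux} now gives $|Q|\ge c\,\theta^{68-99/4}=c\,\theta^{-3/4}a^2$. The lemma follows from \eqref{eq_throat}.
\end{proof}

\begin{proofof}{Theorem \ref{thm_fail}}
For $-1<\alpha<\alpha_*$, combine Lemmas \ref{lem_glue} and \ref{lem_strip}.

For the other range, use Lemma \ref{lem_fast} to fix a compact set $K$ whose Stokes flow $u^\infty=u_{K,e_3}$ satisfies $\|u^\infty\|_{L^\infty}>1$. For $0<\alpha<\infty$, let $u^\alpha$ be the Lam\'{e} flow past $K$ with the same value $e_3$ at infinity. Since $u^\infty\in\mathcal A_\alpha(K,e_3)$,
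\[
  \|Du^\alpha\|^2+\alpha\|\divg u^\alpha\|^2\le\|Du^\infty\|^2.
\]
Every weak limit of $u^\alpha$ as $\alpha\to\infty$ therefore lies in $\mathcal A_\infty(K,e_3)$ and has Dirichlet integral at most $\|Du^\infty\|^2$. So it equals $u^\infty$.

The condition $|u|\le1$ a.e.\ is preserved under weak limits. Hence there is $\alpha^*<\infty$ such that $\|u^\alpha\|_{L^\infty}>1$ for all $\alpha\in(\alpha^*,\infty]$. As $u^\alpha=0$ a.e.\ on $K$, we have $|u^\alpha(x_0)|>1$ at some point $x_0\notin K$. Lemma \ref{lem_glue} completes the proof.
\end{proofof}

\end{document}
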